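# An efficient approximation scheme for node-weighted Steiner tree in planar and minor-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed graph $H$, we give a deterministic $(1+\varepsilon)$-approximation for node-weighted Steiner tree in $H$-minor-free graphs. Its running time is a function of $\varepsilon$ times a polynomial in the input length. The best previous ratio, even for planar graphs, was $2.4$. We compute a vertex set of weight $O_{H,\varepsilon}(\mathrm{OPT})$ that contains a near-optimal solution, and apply to it the vertex contraction decomposition of Bandyapadhyay et al.

## 1. Introduction

In **node-weighted Steiner tree** we are given a graph $G=(V,E)$, nonnegative rational vertex weights $w$, and terminals $T\subseteq V$. A *solution* is a set $U\supseteq T$ with $G[U]$ connected. We seek a solution of minimum weight $\mathrm{OPT}$.

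### Previous results

**Vertex weights.** In general graphs the problem is as hard to approximate as set cover. Demaine, Hajiaghayi and Klein [9] gave a 6-approximation for planar graphs and a constant-factor approximation for $H$-minor-free graphs. The planar ratio was improved to 3 by Moldenhauer [17] and to 2.4 by Berman and Yaroslavtsev [2]. To my knowledge, 2.4 has remained the best ratio.

Byrka, Lewandowski, Meesum, Spoerhase and Uniyal [6] gave a polynomial-time approximation scheme (PTAS) for bipartite planar graphs with weight 1 on one side, weight 0 on the other, and all terminals of weight 1. They left the planar problem open, and singled out as open even the case where terminals may also lie on the weight-0 side.

**Edge weights.** This is a special case, by subdividing edges. Borradaile, Klein and Mathieu [4] gave an efficient PTAS for planar graphs. For $H$-minor-free graphs, Cohen-Addad [7] gave a quasi-polynomial scheme. Le [16] recently gave a randomized PTAS through embeddings into treewidth $O_H(\log n/\varepsilon)$, which leads to running time $n^{O_H(1/\varepsilon)}$.

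### New results

**Theorem 1.** For every fixed $H$, a deterministic algorithm computes a $(1+\varepsilon)$-approximate node-weighted Steiner tree in an $H$-minor-free graph in time $F_H(\varepsilon)\,N^{O_H(1)}$. Here $N$ is the input length and $F_H$ is a computable function.

This settles the planar problem, including the question of [6]. It has two further consequences.

* Subdividing edges preserves $K_h$-minor-freeness for $h\ge4$, so edges may carry weights too. For edge weights alone, this strengthens the Steiner tree result of [16]: the scheme is deterministic, and the exponent of $N$ does not depend on $\varepsilon$.
* The theorem holds for vertex-weighted map graphs given with a planar bipartite witness. Give weight 0 to the auxiliary side of the witness.

The function $F_H$ that we obtain is triply exponential in a polynomial of $1/\varepsilon$.

### Approach

Klein's framework [15] finds a light subgraph containing a near-optimal solution, and then buys and contracts a cheap set of edges to reduce the treewidth. With vertex weights a partition of the edges does not suffice, because one expensive vertex may touch every class. Byrka et al. [6] overcame this for planar graphs. For minor-free graphs we use the key idea of Bandyapadhyay et al. [1], developed for parameterized deletion problems: a contraction decomposition that partitions the *vertices*.

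What remains is to find the light subgraph, which was unknown even for planar graphs. It cannot in general preserve distances between terminals [6]. Ours preserves connection costs only after an unknown set of expensive vertices has been paid for.

The construction draws on moats from primal-dual algorithms [14], on bottleneck Steiner distances [10], and on neighbourhood counting and closure arguments from kernelization in sparse graphs [11, 12, 13].

## 2. Tools and the reduction

Fix $h\ge4$ such that $G$ is $K_h$-minor-free, and let $n=|V|$. We may assume that $G$ is connected, $|T|\ge2$, all weights are integers, and terminals have weight 0. For $Z\subseteq V$, the graph $G/Z$ is obtained by contracting each component of $G[Z]$.

We use three published theorems.

**Theorem A** (Bandyapadhyay et al. [1]). Given a $K_h$-minor-free graph $G$ and an integer $p$, one can partition $V(G)$ in polynomial time into $Z_1,\dots,Z_p$ such that $\mathrm{tw}(G/(Z_i\setminus Z'))=O_h(p+|Z'|)$ for all $i$ and all $Z'\subseteq Z_i$.

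We need only the case $Z'=\emptyset$.

**Theorem B** (Bourneuf and Pilipczuk [5]). Given a $K_h$-minor-free graph with edge lengths and $t>0$, one can compute in polynomial time a totally ordered partition of its vertices with two properties. Each part induces a subgraph of diameter at most $t$. For every $x>1$, from each part only $O_h(x^h)$ parts are weakly $xt$-reachable.

Here a part $Y$ is *weakly $L$-reachable* from a part $X$ if some $X$–$Y$ path of length at most $L$ meets no part earlier than $Y$.

**Theorem C** (Borchers and Du [3], applied to a tree). Let $J$ be a tree with at least two vertices and nonnegative edge lengths $\ell$, and let $j\ge1$ be an integer. There are subtrees $K_1,\dots,K_m$ of $J$ such that:

* each $K_i$ has between 2 and $2^j$ leaves, all of which are leaves of $J$;
* their leaf sets form a connected hypergraph on the leaves of $J$;
* $\sum_i\ell(K_i)\le(1+1/j)\,\ell(J)$.

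We also use two standard exact algorithms for node-weighted Steiner tree. One takes time $3^{|T|}N^{O(1)}$ in any graph [8]. The other takes time $2^{O(\tau\log\tau)}N^{O(1)}$ in graphs of treewidth $\tau$ [6, Lemma 3].

Finally, there is an integer $\alpha=\alpha(h)$ such that all $K_h$-minor-free graphs are $\alpha$-degenerate. In particular they can be oriented with outdegree at most $\alpha$. Put $\nu=\alpha+2^\alpha$. The next lemma is standard (see [13]).

**Lemma 2.** Let $U$ be a vertex set in a $K_h$-minor-free graph. There are at most $\nu|U|$ distinct nonempty sets $N(v)\cap U$ with $v\notin U$.

*Proof.* Keep one representative $v$ for each set, and keep only the edges between representatives and $U$. While some representative has two nonadjacent neighbours, contract it into one of them. Each step adds an edge inside $U$, so there are at most $\alpha|U|$ steps. The remaining neighbourhoods are distinct nonempty cliques of an $\alpha$-degenerate graph on $U$, and there are at most $2^\alpha|U|$ such cliques. ∎

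Our main technical result is the following.

**Theorem 3.** Let $1/\varepsilon\ge400$ be an integer and let $\Delta\ge1$ be a power of two. In time $O_{h,\varepsilon}(1)\,N^{O_h(1)}$ one can compute a set $S\supseteq T$ with the following property. If $\Delta\ge\mathrm{OPT}$, then $w(S)\le C\Delta$ for a computable constant $C=C(h,\varepsilon)$, and $S$ contains a solution of weight at most $\mathrm{OPT}+161\varepsilon\Delta$.

**Proof of Theorem 1 from Theorem 3.** The case $\mathrm{OPT}=0$ is a connectivity test. Otherwise, do the following for every power of two $\Delta\in[1,2w(V)]$ and return the best solution found.

1. Compute $S$, and apply Theorem A to $G[S]$ with $p=\lceil C/\varepsilon\rceil$. Let $Z$ be the lightest class.
2. In $G[S]/Z$, give weight 0 to each vertex representing a component of $G[Z]$. Make it a terminal if that component contains a terminal.
3. Solve this instance of treewidth $O_h(p)$ exactly, if it is feasible, and undo the contractions.

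Consider the choice with $\mathrm{OPT}\le\Delta<2\,\mathrm{OPT}$. Contraction does not increase the optimum, and undoing it adds at most $w(Z)\le\varepsilon\Delta$. So the output has weight at most $\mathrm{OPT}+162\varepsilon\Delta\le(1+324\varepsilon)\mathrm{OPT}$. Rescale $\varepsilon$. ∎

The rest of the paper proves Theorem 3. We assume $\Delta\ge\mathrm{OPT}$; the running time does not depend on this assumption. Fix an inclusion-minimal optimal solution $O$, which is used only in the analysis.

## 3. Moats, links and clusters

Let $d(u,v)$ be the minimum total weight of the *internal* vertices of a $u$–$v$ path, with $d(u,u)=0$. Put
$$f(v)=\min_{x\in T}d(x,v),\qquad g(v)=f(v)+w(v).$$
Thus $g(v)$ is the weight of a lightest path from $v$ to $T$. For adjacent $u,v$ we have $f(v)\le g(u)$.

**Moats.** For $t>0$, let $D_t=\{v:g(v)\le t\}$ and $G_t=G/D_t$. The components of $G[D_t]$ are the *$t$-moats*. The following facts are immediate.

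* Every moat contains a terminal.
* Any two moats, for any values of $t$, are nested or disjoint.
* If $v$ lies in the open neighbourhood $N(A)$ of a $t$-moat $A$, then $f(v)\le t<g(v)$.

**Links.** Let $b(u,v)$ be the least $s$ for which there is a sequence $u,x_1,\dots,x_m,v$, with $m\ge0$ and all $x_i\in T$, whose consecutive members are at $d$-distance at most $s$.

Suppose the internal vertices of some $u$–$v$ path that lie outside $D_t$ have total weight at most $s$. Replacing each internal vertex in $D_t$ by a nearest terminal gives such a sequence, and shows that
$$b(u,v)\le s+2t.\tag{1}$$

For $T\subseteq R\subseteq V$, form $G^R$ from $G$ as follows. For each pair of distinct $u,v\in R$, add a new vertex of weight $2b(u,v)$ adjacent to exactly $u$ and $v$. The new vertices are called *links*. Note that $G^T$ is an induced subgraph of $G^R$. These graphs need not be minor-free. The factor 2 will let us remove all links at the end.

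The *truncated weight* of a set $A\subseteq V$, for a given $t$, is $\sum_{v\in A}\min(w(v),2t)$.

**Lemma 4.** For each $t>0$, one can compute in polynomial time an ordered partition of $V$ into *clusters* with the following properties.

1. Each $t$-moat lies in one cluster. Each vertex of weight greater than $t$ forms a cluster by itself. We call these singleton clusters *large* and all other clusters *small*.
2. Any two vertices of a small cluster, possibly equal, lie in a connected vertex set of $G^T$ of weight at most $9t$. We call this set their *connector*.
3. For $r\ge1$ and $v\in V$, one can compute a set $\Pi_t^r(v)$ of at most $c(r)$ clusters, where $c(r)=O_h(r^h)$ is a positive integer. If $A\subseteq V$ has connected image in $G_t$ and truncated weight at most $rt$, then the earliest cluster meeting $A$ belongs to $\Pi_t^r(v)$ for every $v\in A$.

*Proof.* In $G_t$, put $\hat w=0$ on contracted moats and $\hat w=\min(w,2t)$ elsewhere. Give each edge $uv$ length $\hat w(u)+\hat w(v)+t/n$. Apply Theorem B and pull the partition back to $V$. All edges at a vertex of weight greater than $t$ are longer than $t$, which proves (1).

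Let $\Pi_t^r(v)$ consist of the clusters weakly $(2r+1)t$-reachable from the cluster of $v$. Every path inside the image of $A$ has length at most $2rt+t$, which proves (3).

For (2), the diameter bound gives a path in $G$ between the two vertices whose total weight outside $D_t$ is at most $t$. If this path avoids $D_t$, it is the connector. Otherwise let $p,p'$ be its first and last vertices in $D_t$, and let $x,x'$ be their nearest terminals. Inequality (1) gives $b(x,x')\le3t$. Take the parts of the path before $p$ and after $p'$, lightest paths from $p$ to $x$ and from $p'$ to $x'$, and the link between $x$ and $x'$ if they differ. The total weight is at most $t+2t+6t$. ∎

Choose an arbitrary vertex of each cluster as its *centre*.

**Parameters.** Put
$$r_1=4+1/\varepsilon,\qquad c_1=c(r_1),\qquad k=2^{8c_1/\varepsilon},$$
$$\kappa=174k,\qquad r_2=2\kappa/\varepsilon+18k,\qquad c_2=c(r_2).$$
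Let $t_0$ be the largest integer power of two that is at most $\varepsilon/(n\kappa)$. The *scales* are $t_0,2t_0,4t_0,\dots,\Delta$. From now on, $t$ always denotes a scale.

## 4. Few vertices anchor all moats

There may be far more than $\Delta/t$ moats at scale $t$, because one expensive vertex of $O$ can serve many of them. The next lemma finds a light set of candidates for such vertices without knowing $O$.

**Lemma 5.** One can compute a set $S_0\subseteq V$, and for each scale $t$ a family $\mathcal A_t$ of *selected* $t$-moats, such that:

1. $w(S_0)+\sum_t t|\mathcal A_t|=O_{h,\varepsilon}(\Delta)$;
2. $g(v)\le5w(v)$ for all $v\in S_0$;
3. there exists $X\subseteq S_0$ with $w(X\setminus O)\le\varepsilon\Delta$ such that $N(A)\cap X\neq\emptyset$ for every scale $t$ and every unselected $t$-moat $A$.

*Proof.* Orient each $G_t$ with outdegree at most $\alpha$. Call a vertex $v$ *$t$-heavy* if $w(v)\ge t/4$.

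A *pair* is $e=(A,t)$, where $A$ is a $t$-moat. An *item* is either a vertex $v$, with price $w(v)$, or a pair $(A,t)$, with price $t$. We write $\pi$ for price. For a pair $e=(A,t)$, let $E_e$ consist of $e$ itself and the $t$-heavy out-neighbours of $A$ in $G_t$. Then $|E_e|\le\alpha+1$.

The *closure* of an item set $I$ adds every pair $(A,t)$ such that $A$ is an out-neighbour in $G_t$ of a $t$-heavy vertex of $I\setminus D_t$. A vertex $v$ causes pairs of total price at most $\alpha\sum_{t\le4w(v)}t\le8\alpha w(v)$ to be added.

If $I$ is closed and $e=(A,t)\notin I$, define the *trace* $\tau_e=E_e\cap I$. By closedness, $\tau_e$ is the set of *all* $t$-heavy vertices in $N(A)\cap I$.

**Step 1: $O$ gives a cheap hitting set.** Let $\mathcal P$ be the set of pairs $(A,t)$ such that $N(A)\cap O$ contains no $t$-heavy vertex. We claim that $\pi(\mathcal P)\le6\Delta$.

Pairs with $T\subseteq A$ contribute at most $\sum_t t\le2\Delta$. For any other $(A,t)\in\mathcal P$, the graph $G[O]$ contains a path $u_0,\dots,u_m,v$ with $u_0\in T$, all $u_i\in A$, and $v\notin A$. Since $w(v)<t/4$ and $g(v)>t$, we have $g(u_m)\ge f(v)>3t/4$. Also $f(u_0)=0$ and $f(u_{i+1})\le g(u_i)$. So the intervals $[f(u_i),g(u_i)]$ cover $[0,3t/4]$, and
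$$\sum_{u\in O\cap A}\operatorname{length}\bigl([f(u),g(u)]\cap(t/2,t]\bigr)\ge t/4.$$
Moats of one scale are disjoint, and the intervals $(t/2,t]$ of different scales are disjoint. Hence the left-hand sides sum to at most $w(O)\le\Delta$. This proves the claim.

Let $I^*$ be the closure of $O\cup\mathcal P$. Its vertex items are exactly $O$, and
$$\pi(I^*)\le(8\alpha+7)\Delta.$$
Moreover, $I^*$ meets every $E_e$. Indeed, if $e=(A,t)\notin\mathcal P$, then $A$ has a $t$-heavy neighbour $v\in O$. Depending on the orientation, either $v\in E_e$ or the closure contains $e$.

**Step 2: traces are few.** Let $I$ be closed. For a nonempty trace $\tau$, let $\mu(\tau)\ge1$ be the least weight of a vertex in $\tau$. We claim that, summing over distinct nonempty traces,
$$\sum_\tau\mu(\tau)\le4(\alpha+3)\nu\,\pi(I).\tag{2}$$

Fix a power of two $W\ge1$, and let $U_W$ be the set of vertices of $I$ of weight at least $W$. Suppose the trace $\tau$ of $(A,t)$ satisfies $W\le\mu(\tau)<2W$. Then $t<8W$, so $t\le4W$. Thus all of $U_W$ is $t$-heavy, and $\tau=N(A)\cap U_W$.

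Each of the three values $t\in\{W,2W,4W\}$ gives at most $\nu|U_W|$ such traces, by Lemma 2 applied to $U_W\setminus D_t$ in $G_t$.

Moats with $t<W$ are disjoint from $U_W$, so nested moats have nested neighbourhoods in $U_W$. Fix a size $i\in\{1,\dots,\alpha\}$, and choose one such moat for each distinct trace of size $i$. No two chosen moats are nested, so they are pairwise disjoint. Contracting them and applying Lemma 2 shows that there are at most $\nu|U_W|$ of them.

In total, at most $(\alpha+3)\nu|U_W|$ traces satisfy $W\le\mu(\tau)<2W$. Since $\sum_W2W|U_W|\le4\pi(I)$, inequality (2) follows.

**Step 3: the algorithm.** Put $\Gamma=(\alpha+1)(8\alpha+7)/\varepsilon$. Start with $I=\emptyset$ and perform $\alpha+1$ rounds. In each round, take a new variable $y_e=0$ for each pair $e\notin I$, subject to
$$\sum_{e:\,i\in E_e}y_e\le\pi(i)\qquad\text{for each item } i\notin I\text{ occurring in one of these sets }E_e,$$
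$$\sum_{e:\,\tau_e=\tau}y_e\le\Gamma\mu(\tau)\qquad\text{for each nonempty trace }\tau.$$
Raise the variables one at a time, each until some constraint containing it is tight. Then add to $I$ all items whose constraint is tight, and take the closure.

After the last round, let $S_0$ be the set of vertices in $I$, and let $\mathcal A_t=\{A:(A,t)\in I\}$. Each $v\in S_0$ is a $t$-heavy neighbour of a $t$-moat for some $t$. So $f(v)\le t\le4w(v)$, which proves property 2.

**Step 4: analysis.** Consider one round, and let $I$ be the item set at its start. If $\tau_e\cap O=\emptyset$, then $I^*$ meets $E_e$ in an item outside $I$. Summing the constraints of these items gives
$$\sum_{e:\,\tau_e\cap O=\emptyset}y_e\le\pi(I^*).\tag{3}$$

Apply (3) to the pairs with empty trace, and the trace constraints together with (2) to the others. This gives
$$\sum_e y_e\le\pi(I^*)+4\Gamma(\alpha+3)\nu\,\pi(I).$$
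The tight items have total price at most $(\alpha+1)\sum_ey_e$, and taking the closure multiplies the price by at most $1+8\alpha$. So the round ends with price $O_{h,\varepsilon}(\pi(I)+\Delta)$. There are $\alpha+1$ rounds, which proves property 1.

Let $X$ consist of $O\cap S_0$ and, for each round, a lightest vertex of every tight trace disjoint from $O$. By (3), each round contributes weight at most $\pi(I^*)/\Gamma$ outside $O$. Thus $w(X\setminus O)\le\varepsilon\Delta$. By construction, $X$ meets every trace that was ever tight.

Finally, suppose that $e=(A,t)$ is never added to $I$. In every round some constraint containing $y_e$ is tight. This is never the constraint of the item $e$, and it can be the constraint of a vertex of $E_e$ in at most $\alpha$ rounds. So in some round it is the constraint of the trace $\tau_e\subseteq N(A)$, and $X$ meets this trace. This proves property 3. ∎

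## 5. Construction of $S$

Choose a representative terminal in each selected moat. Let $Y_t$ consist of the representatives of $\mathcal A_t$ and the vertices of $S_0\setminus D_t$. Define
$$m_t(v)=\bigl|\{y\in Y_t:\{v\}\in\Pi_t^{r_1}(y)\}\bigr|,$$
$$B=\Bigl\{v:\ g(v)\le5w(v)\ \text{ and }\ \sum_t t\,m_t(v)\ge\varepsilon w(v)\Bigr\},$$
$$Y_t^+=Y_t\cup(B\setminus D_t).$$

A vertex with $g(v)\le5w(v)$ lies outside $D_t$ only at scales $t<5w(v)$, and these scales sum to at most $10w(v)$. Lemma 5 therefore gives $\sum_t t|Y_t|=O_{h,\varepsilon}(\Delta)$. Since $\sum_v m_t(v)\le c_1|Y_t|$, we have $w(B)\le(c_1/\varepsilon)\sum_t t|Y_t|$. Consequently,
$$w(S_0)+w(B)+\sum_t t|Y_t^+|=O_{h,\varepsilon}(\Delta).\tag{4}$$

The set $S$ contains $S_0$, $B$, and all vertices of weight 0, including $T$. In addition, for every scale $t$ and every $y\in Y_t^+$, we add the following to $S$, omitting links.

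* **(S1)** Every centre of a cluster in $\Pi_t^{r_2}(y)$ whose weight is at most $r_2t$.
* **(S2)** If the cluster of $y$ is small, the connector between $y$ and its centre.
* **(S3)** For each nonempty set $Q$ of centres of clusters in $\Pi_t^{r_2}(y)$, compute a minimum-weight connected set $U_Q\supseteq Q$ in $G^T$. Add $U_Q\setminus Q$ if its weight is at most $r_2t$.

Each pair $(t,y)$ adds weight at most $(c_2r_2+9+2^{c_2}r_2)\,t$. By (4), $w(S)\le C(h,\varepsilon)\Delta$. Each Steiner problem in (S3) has at most $c_2$ terminals, so the running time is as claimed.

It remains to show that $S$ contains a good solution.

**Prepaid vertices.** With $X$ from Lemma 5, put
$$R=T\cup X\cup(O\cap B)\subseteq S.$$
Define the *cost* of a vertex of $G^R$ to be 0 if it lies in $R$, and its weight otherwise. Since $R\cup O=X\cup O$,
$$w(R)+\operatorname{cost}(O)\le\mathrm{OPT}+\varepsilon\Delta.\tag{5}$$
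Let $\widehat G$ be the subgraph of $G^R$ induced by $S$ and all links.

**Anchors.** For $q\in R$ and a scale $t$, define the *anchor* $a_t(q)$ as follows.

* If $q\notin D_t$, it is $q$ itself.
* If $q$ lies in a selected $t$-moat, it is the representative of that moat.
* If $q$ lies in an unselected $t$-moat $A$, it is a vertex of $N(A)\cap X$.

In all cases $a_t(q)\in R\cap Y_t^+$. If $q\in T$, then $a_t(q)\in Y_t$. If $a_t(q)\ne q$, then $a_t(q)$ lies in or is adjacent to the moat of $q$. In that case, by (1), the link between $q$ and $a_t(q)$ costs at most $4t$.

## 6. Reducing the degrees of expensive vertices

**Lemma 6.** The graph $G^R$ contains a tree $F$ that includes $R$, has all its leaves in $R$, and satisfies
$$\operatorname{cost}(F)\le\operatorname{cost}(O)+157\varepsilon\Delta,\qquad \sum_{v\in F}\deg_F(v)\operatorname{cost}(v)\le8c_1\Delta.$$

*Proof.* Root a spanning tree of $G[O]$ at a terminal. All its leaves are terminals, by minimality of $O$. At each vertex that has children, choose one child edge. The chosen edges partition $O$ into vertex-disjoint downward paths, which we call *legs*. Each leg $P$ ends in a terminal $x_P$. Each leg other than the one containing the root *hangs* by one edge from the parent of its top vertex.

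Fix $v\in O\setminus R$ with $w(v)\ge1$. Let $\theta$ be the largest scale that is at most $\varepsilon w(v)/c_1$. It exists and satisfies $\theta>\varepsilon w(v)/(2c_1)$.

A leg $P$ hanging from $v$ is *active* at a scale $t\le\theta$ if $w(P)\le t/\varepsilon$. It is *short* if it is active at $\theta$, and *long* otherwise. Every long leg satisfies
$$w(v)<2c_1w(P).\tag{6}$$

Suppose $v$ has a short leg. Then $f(v)\le\theta/\varepsilon\le w(v)$. Since $v\in O\setminus R$, we have $v\notin B$, and hence
$$\sum_t t\,m_t(v)<\varepsilon w(v).\tag{7}$$
We now join the short legs at $v$ cheaply into a bounded number of groups.

**Labels.** Let $P$ be active at $t\le\theta$, and put $a=a_t(x_P)$. The set $\{a\}\cup P\cup\{v\}$ has connected image in $G_t$ and truncated weight at most $r_1t$. Its earliest cluster $Z$ therefore lies in $\Pi_t^{r_1}(a)\cap\Pi_t^{r_1}(v)$. Note that $\{v\}$ is a cluster, because $w(v)>t$.

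If $Z\ne\{v\}$, label $P$ by $Z$. There are at most $c_1$ labels of this kind. If $Z=\{v\}$, label $P$ by the cluster of $a$. In this case $a$ is counted by $m_t(v)$. So there are at most $m_t(v)+c_1$ labels in total, and the label of $P$ always meets $P\cup\{a\}$.

We claim that two active legs $P,P'$ with the same label are joined in $G^R$ by a path of cost at most $17t$, including its ends. Choose vertices $p\in P\cup\{a_t(x_P)\}$ and $p'\in P'\cup\{a_t(x_{P'})\}$ in their common label. If this cluster is small, take the connector of $p$ and $p'$. If it is large, then $p=p'$. As the legs are disjoint, this vertex is then an anchor and has cost 0. If $p\notin P$, add $x_P$ and the link from $x_P$ to $p$, and do likewise for $p'$. The resulting connected set meets both legs and costs at most $9t+4t+4t$. This proves the claim.

**Grouping.** Process the scales $t_0,\dots,\theta$ in increasing order. At scale $t$, make each newly active leg a group by itself. While two different groups contain legs with the same label, join those legs as above and merge the groups.

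After scale $t$ there are at most $m_t(v)+c_1$ groups. By (7), the final number of groups is at most $\varepsilon w(v)/\theta+c_1\le3c_1$.

The number of merges at a scale is at most the number of newly active legs plus the number of groups left from the previous scale. A leg $P$ that first becomes active at $t$ satisfies $t\le t_0+2\varepsilon w(P)$. So the joining paths for $v$ cost at most
$$17\sum_{P\text{ short}}\bigl(t_0+2\varepsilon w(P)\bigr)+34\sum_{t\le\theta}t\,\bigl(m_t(v)+c_1\bigr).$$
By (7) and the choice of $\theta$, the last sum is at most $3\varepsilon w(v)$. Summing over all $v$, the joining paths cost at most $17(nt_0+8\varepsilon\Delta)\le153\varepsilon\Delta$.

**The new tree.** In each final group, delete the hanging edges of all legs but one. Then add all joining paths. The graph stays connected, because the legs are intact and each group is connected and still attached to its vertex $v$.

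Next, add a lightest path from each $u\in X\setminus O$ to $T$. It costs at most $f(u)\le4w(u)$, so these paths cost at most $4\varepsilon\Delta$ in total. The graph now contains $R$ and satisfies the cost bound.

The contributions to $\sum_v\deg(v)\operatorname{cost}(v)$ are at most:

* $2\Delta$ from edges inside legs and from the lower ends of hanging edges;
* $3c_1\Delta$ from the upper ends of the retained hanging edges of short legs;
* $2c_1\Delta$ from the upper ends of the hanging edges of long legs, by (6);
* $2\cdot157\varepsilon\Delta\le\Delta$ from the added paths.

The total is at most $8c_1\Delta$. Take a spanning tree and repeatedly delete leaves outside $R$. ∎

## 7. Trees with few leaves

Let $M$ be a set of nodes of a tree that includes all its leaves. *Cutting at $M$* partitions the edges into subtrees, called *pieces*, whose leaves lie in $M$ and whose other nodes do not. The leaves of a piece are its *ends*. There are at most $|M|-1$ pieces, and they have at most $2|M|$ ends in total, counted with multiplicity.

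**Lemma 7.** Let $K$ be a tree with between 2 and $k$ leaves, whose nodes have labels from a totally ordered set, with repetitions allowed. Say that a leaf $y$ *sees* a node $v$ if no label on the path $K[y,v]$ is smaller than the label of $v$. Then there is a set $M$ of at most $8k$ nodes, including all leaves, such that for each piece obtained by cutting at $M$, some leaf of $K$ sees all ends of that piece.

*Proof.* Call a node *visible* if some leaf sees it. All leaves are visible. Let $A$ be a component of the invisible nodes. We first show that one leaf sees all of $N(A)$.

Let $m\in A$ have the smallest label in $A$. Let $u\in N(A)$, and let $y$ be a leaf that sees $u$. We have $K[y,m]\subseteq K[y,u]\cup A$. If the label of $m$ were at most that of $u$, then $y$ would see $m$. Hence every label in $N(A)$ is smaller than every label in $A$.

Now choose $u^*\in N(A)$ with the largest label, and a leaf $y^*$ that sees it. For each $u\in N(A)$ we have $K[y^*,u]\subseteq K[y^*,u^*]\cup A\cup\{u\}$. So $y^*$ sees $u$.

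Let $M_0$ consist of the leaves, the visible nodes of degree at least 3, and the sets $N(A)$ for those $A$ that contain a node of degree at least 3. Contracting every $A$ gives a tree with the same leaves. In that tree, the nodes of degree at least 3 have total degree at most $3k$. Hence $|M_0|\le4k$.

After cutting at $M_0$, each piece is either some $A\cup N(A)$, which we have handled, or a path with visible ends. On each such path, add a node $m$ of smallest label to $M_0$. A leaf that sees an end of the path also sees $m$, so the resulting subpaths have the required property. The final set has at most $2|M_0|\le8k$ nodes. ∎

**Lemma 8.** Let $K$ be a tree in $G$ with between 2 and $k$ leaves, all in $R$. Suppose its internal vertices have total weight $\lambda\le2\Delta$. Then its leaves lie in a connected vertex set of $\widehat G$ of cost at most $(1+\varepsilon)\lambda$.

*Proof.* If $\lambda=0$, then $K$ itself lies in $S$. Otherwise $\lambda\ge1$. Let $t$ be the largest scale that is at most $\varepsilon\lambda/\kappa$. Then $t>\varepsilon\lambda/(2\kappa)$, so
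$$\lambda+18kt\le r_2t.\tag{8}$$

Form an abstract tree $K^+$ from $K$ as follows. To each leaf $q$ with $a_t(q)\ne q$, attach a new pendant node representing $a_t(q)$. Every leaf of $K^+$ now represents a vertex of $R\cap Y_t^+$. Label each node by the scale-$t$ cluster of the vertex it represents. Apply Lemma 7 to obtain $M$, and cut $K^+$ at $M$.

Each path of $K^+$ represents a set with connected image in $G_t$ and truncated weight at most $\lambda+4kt\le r_2t$. So whenever a leaf $y$ sees a node, the cluster of that node lies in $\Pi_t^{r_2}(y)$. For a piece $J$, let $Q_J$ be the set of centres of the clusters of its ends. By Lemma 7, $Q_J$ is one of the sets considered in (S3).

**Each piece has a replacement in $\widehat G$.** Let $J$ have $e_J\le k$ ends and $n_J\le k$ new pendant edges. Let $\lambda_J$ be the weight of the internal vertices of $K$ that lie in $J\setminus M$. Start with the vertices represented by $J$, and add two kinds of connectors.

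* For each new edge in $J$, attached at $q$, choose $q'$ in the moat of $q$ that is equal or adjacent to $a_t(q)$. Add the connector of $q$ and $q'$.
* For each end of $J$ in a small cluster, add its connector to the centre. Ends in large clusters already belong to $Q_J$.

The result is a connected set in $G^T$ containing $Q_J$. Each of its vertices is counted in $\lambda_J$, lies in $Q_J$, or lies in a connector. Therefore
$$w(U_{Q_J}\setminus Q_J)\le\lambda_J+9t(e_J+n_J).\tag{9}$$
By (8) this is at most $r_2t$, so (S3) places $U_{Q_J}\setminus Q_J$ in $\widehat G$.

Each centre in $Q_J$ either has weight at most $t$, or lies in $R$, or is an internal vertex of $K$ belonging to $M$. In the last case its weight is at most $\lambda\le r_2t$. By (S1) and $R\subseteq S$, all these centres lie in $S$.

**Assembly.** Take the union of all sets $U_{Q_J}$. It is connected, because pieces that share an end share a centre. For each leaf $q$ of $K$, add $q$, its anchor, the link between them if they differ, and the connector from (S2) if the anchor's cluster is small. We obtain a connected set in $\widehat G$ that contains all leaves of $K$.

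By (9), the sets $U_{Q_J}\setminus Q_J$ cost at most $\sum_J\lambda_J+9t(16k+k)$ in total. The centres cost at most $8kt$ plus the weight of the internal vertices of $K$ in $M$. The additions for the leaves cost at most $13kt$. The total is at most
$$\lambda+(153+8+13)kt=\lambda+\kappa t\le(1+\varepsilon)\lambda.\qquad∎$$

## 8. Completing the proof of Theorem 3

**Splitting the tree.** Take $F$ from Lemma 6. Give each edge $uv$ length $\ell(uv)=\operatorname{cost}(u)+\operatorname{cost}(v)$, so that $\ell(F)\le8c_1\Delta$. Cut $F$ at $R$. A piece containing a link consists of that link and its two neighbours, so it already lies in $\widehat G$.

Every other piece $J$ is a tree in $G$. Apply Theorem C to it with $j=8c_1/\varepsilon$, obtaining subtrees $K_i$ with at most $k$ leaves each.

Let $v$ be an internal vertex of $J$. The leaf sets of the $K_i$ induce a connected hypergraph on the $\deg_J(v)$ components of $J-v$. A subtree containing $v$ meets $\deg_{K_i}(v)$ of these components, and any other subtree meets only one. Hence
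$$\sum_{i:\,v\in K_i}\bigl(\deg_{K_i}(v)-1\bigr)\ge\deg_J(v)-1,$$
or equivalently,
$$|\{i:v\in K_i\}|-1\le\sum_{i:\,v\in K_i}\deg_{K_i}(v)-\deg_J(v).$$
Multiply by $\operatorname{cost}(v)$ and sum over $v$. The leaves of $J$ have cost 0, so
$$\sum_i\operatorname{cost}(K_i)-\operatorname{cost}(J)\le\sum_i\ell(K_i)-\ell(J)\le\ell(J)/j.$$
Over all pieces, the increase in cost is at most $\ell(F)/j\le\varepsilon\Delta$.

**Moving into $\widehat G$.** The internal vertices of each $K_i$ lie outside $R$. Their total weight is therefore $\operatorname{cost}(K_i)\le\operatorname{cost}(F)\le2\Delta$. Replace each $K_i$ using Lemma 8, and keep the pieces that contain links. This gives a connected set in $\widehat G$ that contains $R$ and has cost at most
$$(1+\varepsilon)\bigl(\operatorname{cost}(O)+158\varepsilon\Delta\bigr)\le\operatorname{cost}(O)+160\varepsilon\Delta\le2\Delta.\tag{10}$$

**Removing links.** Among the connected sets of $\widehat G$ that contain $R$, choose $U$ of minimum cost and, subject to that, with the fewest links. Suppose $U$ contains a link between $u,v\in R$. Write its cost as $2s$, where $s=b(u,v)$. By (10), $s\le\Delta$.

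By the choice of $U$, deleting this link leaves two components, one containing $u$ and the other containing $v$. The sequence defining $b(u,v)$ lies in $R\subseteq U$. So two consecutive members $p,p'$ lie in different components, and $d(p,p')\le s$. Take a path in $G$ that attains $d(p,p')$.

* If $s=0$, this path lies in $S$ and has cost 0. Using it in place of the link reduces the number of links without increasing the cost.
* If $s>0$, Lemma 8 applied to this path reconnects the two components in $\widehat G$ at cost at most $(1+\varepsilon)s<2s$.

Both cases contradict the choice of $U$. Thus $U$ contains no link, and so it is a solution in $G$ contained in $S$. By (5) and (10),
$$w(U)=w(R)+\operatorname{cost}(U)\le\mathrm{OPT}+161\varepsilon\Delta.$$
This proves Theorem 3, and with it Theorem 1. ∎
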